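# Gradient regularity for hypoelliptic $p$-Laplace evolution equations and applications to kinetic and sub-Riemannian diffusions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study evolution equations of $p$-Laplace type, $1<p<\infty$, in which diffusion acts in some directions and reaches the others only through commutators. We begin by estimating the increments of a bounded weak solution in a degenerate direction. This lets us freeze the degenerate variables one at a time and approximate the solution by solutions of an ordinary parabolic equation. We deduce that the solution is Hölder continuous and that, for the $p$-Laplacian with a Hölder coefficient, so is its gradient in the diffusive directions. The results apply, for every $p$ and in every dimension, to the kinetic $p$-Laplace equation and to the parabolic $p$-Laplace equation on Carnot groups.

## 1. Introduction

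This paper concerns the interior regularity of solutions of the kinetic $p$-Laplace equation
$$\partial_tu+v\cdot\nabla_xu=\operatorname{div}_v\big(|\nabla_vu|^{p-2}\nabla_vu\big),\qquad 1<p<\infty,\tag{1.1}$$
and, more generally, of
$$Yu=\operatorname{div}_X\mathcal A(z,Xu)+f.\tag{1.2}$$
The vector fields $Y,X_1,\dots,X_d$ generate the Lie algebra of a nilpotent group. We write $Xu=(X_1u,\dots,X_du)$ and $\operatorname{div}_X\sigma=\sum_lX_l\sigma_l$, and $\mathcal A(z,\xi)$ behaves like $|\xi|^{p-2}\xi$.

Bounded solutions of (1.1) that do not depend on $x$ are Hölder continuous together with their gradient, by the theory of DiBenedetto and Friedman [7, 8]. We want the same conclusion for all bounded solutions. The obstacle is the interaction of two degeneracies. There is no diffusion in $x$, so regularity in $x$ must be transferred from $v$. But the diffusion in $v$ itself vanishes or blows up where $\nabla_vu=0$.

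Four methods are relevant to equations with missing directions.

i) De Giorgi–Moser iteration, combined with a transfer of regularity.

ii) The Krylov–Safonov method.

iii) Differentiation of the equation, starting with fractional difference quotients along commutators.

iv) Reduction to the sections on which the equation is nondegenerate.

To our knowledge, they have given the following.

- For $p=2$, method (i) yields boundedness and Hölder continuity with measurable coefficients [24, 26, 14, 9]. Garain and Nyström [13] treated nonlinear kinetic equations of quadratic growth and raised the case $p\ne2$ as an open problem. That case and its nonlocal versions were taken up recently in [10, 23]. We know of no proof there or elsewhere that bounded solutions of (1.1) are continuous.
- Method (ii) has recently been extended to kinetic equations [15, 21]. It requires uniform ellipticity in $v$.
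- When $Y=\partial_t$, a Harnack inequality holds for $p\ge2$ [1]. In the Heisenberg group, method (iii) settles the stationary problem [22]. For the evolution problem it gives Hölder gradients for the nondegenerate regularization with $p\ge2$ [4], and Lipschitz bounds for the degenerate equation with $2\le p\le4$ [5].
- Method (iv) comes from infinite-dimensional Bellman equations [20, 25, 6].

Our starting point is the partial regularity theorem of de Feo, Federico and Święch [6] for control problems with delay. They obtain a modulus of continuity in the degenerate variable by comparing two trajectories. With it they freeze that variable, so that each section solves a uniformly elliptic equation up to a controlled error. Known estimates for the sections and an interpolation then give a continuous partial gradient.

We follow this scheme. The required modulus is not available for local solutions, and Proposition 4.5 supplies it in every $L^m$. For (1.1) its exponent exceeds the critical value $1/3$ for all $p>1$. We freeze variables by averaging, in place of the penalization in [6] (Lemma 5.1 and Proposition 5.2). The outcome is our main result, Theorem 6.3. **For every $1<p<\infty$ and bounded $f$:**

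- **bounded weak solutions of (1.2) are locally Hölder continuous if $\mathcal A$ is measurable in $(t,v)$ and continuous in $x$;**
- **$Xu$ is locally Hölder continuous if $\mathcal A=a(z)|\xi|^{p-2}\xi$ with $a$ Hölder continuous.**

We do not treat coefficients that are merely measurable in $x$, and we do not prove a Harnack inequality.

Several tools are borrowed. The use of a linear fundamental solution in Lemma 4.2 follows [24]. The test function in Lemma 4.4 is of Bernstein type. The iteration in Proposition 4.5 is related to those of Domokos [11] and of Brasco, Lindgren and Schikorra [2]. Working from the center of the group towards the first layer goes back to Capogna [3].

Section 2 contains the assumptions, and Section 3 describes the quotient groups and the scaling. The a priori estimates are in Section 4 and the reduction is in Section 5. The main theorem is proved in Section 6 and applied to the two model equations in Section 7.

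## 2. The equation: Setup and assumptions

Fix $1<p<\infty$ and let $p'=p/(p-1)$. We write $\|\cdot\|_q$ for the $L^q$ norm and $\operatorname{osc}$ for the essential oscillation.

**Assumption 2.1.** The finite-dimensional real Lie algebra $\mathfrak g$ is generated by linearly independent elements $Y,X_1,\dots,X_d$. For all $\rho,T>0$, the map $X_l\mapsto\rho X_l$, $Y\mapsto TY$ extends to an automorphism $D_{\rho,T}$.

A bracket containing $i$ letters $X_l$ and $j$ letters $Y$ is multiplied by $\rho^iT^j$ under $D_{\rho,T}$. Hence $\mathfrak g$ is nilpotent. Complete the generators to a basis by brackets $Z_1,\dots,Z_n$ of types $(i_k,j_k)$, with $2\le i_1+j_1\le\dots\le i_n+j_n$.

We identify the simply connected group $\mathbb G$ of $\mathfrak g$ with $\mathbb R^{1+d+n}$ through
$$z=(t,v,x)\longleftrightarrow\exp\Big(tY+\sum v_lX_l+\sum x_kZ_k\Big).$$
The elements of $\mathfrak g$ act as left-invariant vector fields and have zero divergence. Lebesgue measure is invariant, and the components $(t,v)$ add under the group law. We put $Q_R=(-R,R)^{1+d+n}$.

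Let $\Omega\subset\mathbb G$ be open.

**Assumption 2.2.** The map $\mathcal A:\Omega\times\mathbb R^d\to\mathbb R^d$ is Borel, $\mathcal A(z,0)=0$, and there is $\Lambda\geq1$ such that, for all $z$ and $\xi\ne\eta$,
$$(\mathcal A(z,\xi)-\mathcal A(z,\eta))\cdot(\xi-\eta)\ge\Lambda^{-1}(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,$$
$$|\mathcal A(z,\xi)-\mathcal A(z,\eta)|\le\Lambda(|\xi|+|\eta|)^{p-2}|\xi-\eta|.$$

**Assumption 2.3.** We have $f\in L^\infty(\Omega)$ and, for some modulus of continuity $\omega_{\mathcal A}$,
$$|\mathcal A(t,v,x,\xi)-\mathcal A(t,v,\tilde x,\xi)|\le\omega_{\mathcal A}(|x-\tilde x|)\,|\xi|^{p-1}.$$

A *bounded weak solution* is a function $u\in L^\infty(\Omega)$ with $Xu\in L^p_{\rm loc}(\Omega)$ that satisfies (1.2) in distributions.

Constants may change from line to line. They depend on $\mathbb G,p,\Lambda$ and on the exponents and domains fixed in each statement.

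## 3. Quotients, scaling and approximate solutions

### 3.1. Removing the last variable

Let $n\ge1$ and write $z=(z',x_n)$. The element $Z_n$ is central, and multiplication by $\exp(hZ_n)$ is the shift $x_n\mapsto x_n+h$. We set
$$\Delta_hu(z)=u(z',x_n+h)-u(z),\qquad(i,j)=(i_n,j_n).$$
The quotient $\mathfrak g/\mathbb RZ_n$ satisfies Assumption 2.1. Its group $\mathbb G'$ has coordinates $z'$, and we mark its objects by a prime. There are polynomials $q_0,\dots,q_d$ such that
$$Y=Y'+q_0(z')\partial_{x_n},\qquad X_l=X_l'+q_l(z')\partial_{x_n}.\tag{3.1}$$
If $n=0$, then $Y=\partial_t$ and $X=\nabla_v$.

### 3.2. Intrinsic scaling

We shall need equations with an error in the flux:
$$Yu=\operatorname{div}_X\big(\mathcal A(z,Xu)+e\big)+f.\tag{3.2}$$
Given $z_0$ and $\mu,R>0$, put
$$\tilde u(z)=\mu\,u(\hat z),\qquad\hat z=z_0\,D_{R,T}z,\qquad T=\mu^{p-2}R^p.\tag{3.3}$$
Then $\tilde u$ solves (3.2) with data
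$$(\mu R)^{p-1}\mathcal A\big(\hat z,\xi/(\mu R)\big),\qquad(\mu R)^{p-1}e(\hat z),\qquad R(\mu R)^{p-1}f(\hat z).$$
Assumption 2.2 is preserved with the same $\Lambda$.

For a growth exponent $\theta\in(0,1]$ and $0<r\le1$, define
$$\kappa=p+\theta(2-p)>1,\qquad S_r=D_{r,r^\kappa},\qquad\mathcal Q_r=S_rQ_1,\qquad u_r=r^{-\theta}u\circ S_r.$$
This is (3.3) with $z_0=0$, $R=r$ and $\mu=r^{-\theta}$. Fix $M$, independent of $\theta$, such that $\det S_r\ge r^M$ for $r\leq1$. Then $Q_{r^M}\subset\mathcal Q_r\subset Q_r$. We say that $u$ has *growth $\theta$ on $[s,1]$* if
$$\operatorname{osc}_{\mathcal Q_r}u\le r^\theta\qquad\text{for all }r\in[s,1].$$

From now on $\mathcal A_0=\mathcal A_0(t,v,\xi)$ denotes a field that satisfies Assumption 2.2 and does not depend on $x$. We often omit $(t,v)$.

**Definition 3.1.** A function $u$ is an *$\varepsilon$-solution* for $\mathcal A_0$ if $\operatorname{osc}_{Q_1}u\le1$, $Xu\in L^p(Q_1)$, and (3.2) holds in $Q_1$ with $\mathcal A=\mathcal A_0$ and $\|e\|_{p'}+\|f\|_{p'}\le\varepsilon$.

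If in addition $\operatorname{osc}_{\mathcal Q_r}u\le r^\theta$, then $u_r$ is an $r^{-M}\varepsilon$-solution for the rescaled field, which we call $\mathcal A_{0,r}$.

## 4. Estimates for solutions and their increments

**Lemma 4.1.** For $k=1,2$, let $u_k$ be bounded, with $Xu_k\in L^p$ and $Yu_k=\operatorname{div}_X\sigma_k+f_k$, where $\sigma_k,f_k\in L^{p'}$. If $\Phi\in C^2(\mathbb R^2)$, then
$$Y\Phi=\operatorname{div}_X\Big(\sum_k\Phi_k\sigma_k\Big)-\sum_{k,l}\Phi_{kl}\,\sigma_k\cdot Xu_l+\sum_k\Phi_kf_k,$$
where $\Phi$ and its derivatives are evaluated at $(u_1,u_2)$.

*Proof.* Group convolution on the left with a smooth approximate identity commutes with $Y$ and $X_l$. The formula holds for the mollified functions. Along a subsequence these converge boundedly almost everywhere, their $X$-gradients converge in $L^p_{\rm loc}$, and the data converge in $L^{p'}_{\rm loc}$. So every term passes to the limit. ∎

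**Lemma 4.2.** Let $g,F,S$ have compact support, let $g,Xg,F,S\in L^1(\mathbb G)$, and suppose $Yg=\operatorname{div}_XF+S$. There is $q=q(\mathbb G)>1$ such that
$$\|g\|_q\le C\big(\|g\|_1+\|Xg\|_1+\|F\|_1+\|S\|_1\big).\tag{4.1}$$
If $n\ge1$, then for all $h\in\mathbb R$ and $\rho,T>0$,
$$\|\Delta_hg\|_1\le C\Big(\frac{|h|}{\rho^iT^j}\Big)^{\frac1{i+2j}}\Big(\|g\|_1+\rho\|Xg\|_1+\frac T\rho\|F\|_1+T\|S\|_1\Big).\tag{4.2}$$

*Proof.* Use the dilations $D_{r,r^2}$, with homogeneous norm $\|z\|$ and homogeneous dimension $N\ge3$. The operator $\mathcal L=Y-\sum X_l^2$ and its transpose are homogeneous of degree two, and hypoelliptic by Hörmander's theorem. By [12, Section 2] there is a kernel $\Gamma$, smooth off the origin and homogeneous of degree $2-N$, such that $g=(\mathcal Lg)*\Gamma$ for every compactly supported distribution $g$.

Let $\Gamma_0$ be $\Gamma$ times a cutoff equal to one near the origin. A superscript $R$ denotes the right-invariant counterpart of an operator. Since $\mathcal L^R\Gamma$ is the Dirac mass, $\Gamma_1=\mathcal L^R(\Gamma-\Gamma_0)$ belongs to $C_c^\infty$. From $\mathcal Lg=\operatorname{div}_X(F-Xg)+S$ we get
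$$g=\sum_l(F_l-X_lg)*X_l^R\Gamma_0+S*\Gamma_0+g*\Gamma_1.$$
Put $k=i+2j\ge2$. Each kernel $K$ in this formula has compact support and satisfies
$$|K|\le C\|z\|^{1-N},\qquad|\partial_{x_n}K|\le C\|z\|^{1-N-k}.$$
Thus $K\in L^q$ for $q<N/(N-1)$. Splitting the integral where $\|z\|$ is a large multiple of $|h|^{1/k}$ gives $\|\Delta_hK\|_1\le C|h|^{1/k}$.

Young's inequality now gives (4.1), and (4.2) for $\rho=T=1$. Applying the latter to $g\circ D_{\rho,T}$ gives the general case. ∎

**Lemma 4.3.** Let Assumption 2.2 hold. Let $u$ solve (3.2) in $Q_1$, with $\operatorname{osc}u\le1$ and $Xu\in L^p$.

(i) We have $\int_{Q_{3/4}}|Xu|^p\le C\big(1+\|e\|_{p'}^{p'}+\|f\|_{p'}\big)$.

(ii) Suppose $e=0$ and $|f|\le1$. Given open sets $V\Subset W\subset Q_1$ and $\eta>0$, there is $\delta>0$, independent of $u$, such that for every $k\in\mathbb R$,
$$|\{u>k\}\cap W|\le\delta\quad\Longrightarrow\quad u\le k+\eta\ \text{ a.e. in }V.$$

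*Proof.* For (i), subtract a constant so that $|u|\le1$. Apply Lemma 4.1 to $u^2$, test with the $p$-th power of a cutoff, and use Young's inequality.

For (ii), taking $\delta<|W|$ ensures $(u-k)_+\le1$. Let $W_N$ be the neighborhood of $V$ of radius $2^{-N}\operatorname{dist}(V,\partial W)$, and set
$$k_N=k+\eta(1-2^{-N}),\qquad A_N=|\{u>k_N\}\cap W_N|.$$
Let $\zeta$ be a cutoff between $W_{N+1}$ and $W_N$, and let $y=(u-k_N)_+$. Lemma 4.1 for $y^3$, tested with $\zeta^p$, gives
$$\int y|Xu|^p\zeta^p\le C^{N+1}A_N.$$
The same identity then shows that $g=\zeta^py^3$ satisfies the hypotheses of Lemma 4.2, with all four $L^1$ norms at most $C^{N+1}A_N$. By (4.1), $A_{N+1}\le C^{N+1}A_N^q$. Hence $A_N\to0$ if $A_0$ is small. ∎

For the rest of this section $n\ge1$, and $u$ is an $\varepsilon$-solution with $\varepsilon\le1$, normalized by $|u|\le1$. Define
$$b=\frac{|p-2|}p<1,\qquad c=(2-p)_+<1.$$
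For $0<|h|\le1/4$, let $u_1=u(z',x_n+h)$ and $u_2=u$. On $Q_{1/2}$ set
$$w=u_1-u_2,\qquad G=|Xu_1|+|Xu_2|,\qquad\tau=\mathcal A_0(Xu_1)-\mathcal A_0(Xu_2),$$
$$E=G^{p-2}|Xw|^2,\qquad H=E/w^2+G^p.$$
We take $E=0$ where $G=0$. Since $Xw=0$ a.e. on $\{w=0\}$, we may also take $E/w^2=0$ there.

We have $|w|\le1$, and $\|G\|_p\le C$ by Lemma 4.3(i). With $y=|Xw|/G\le1$,
$$E=y^2G^p,\qquad|Xw|^p=y^pG^p,\qquad|\tau|^{p'}\le Cy^{p'}G^p.\tag{4.3}$$
It follows that $|Xw|^p\le H|w|^{\min\{p,2\}}$ and $|\tau|^{p'}\le CH|w|^{\min\{p',2\}}$. Equivalently,
$$|Xw|\le(H|w|^c)^{1/p}|w|^{1-b},\qquad|\tau|\le CH^{1/p'}|w|^{1-c/p}.\tag{4.4}$$

The next estimate controls the gradient on the set where $w$ is large. It takes the place of a Lipschitz bound.

**Lemma 4.4.** For $m\ge2$ and $0<R_1<R_2\le1/2$,
$$\int_{Q_{R_1}}H|w|^m\le C\int_{Q_{R_2}}|w|^{m-c}+C\varepsilon.$$

*Proof.* Both $u_1$ and $u_2$ solve (3.2) with the field $\mathcal A_0$. Apply Lemma 4.1 to
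$$\Phi=|w|^m\psi,\qquad\psi=1+\delta(u_1^2+u_2^2),$$
and test with $\zeta^p$, where $\zeta$ is a cutoff between the two cubes. Since $\|G\|_p\le C$, the terms containing $e$ or $f$ contribute at most $C\varepsilon$.

For $\sigma_k=\mathcal A_0(Xu_k)$ we have
$$\begin{aligned}\sum\Phi_{kl}\,\sigma_k\cdot Xu_l={}&m(m-1)\psi|w|^{m-2}\tau\cdot Xw+2\delta|w|^m\sum\sigma_k\cdot Xu_k\\&+2\delta m|w|^{m-2}w\sum u_k\big(\tau\cdot Xu_k+\sigma_k\cdot Xw\big).\end{aligned}$$
The first line is at least $C^{-1}(|w|^{m-2}E+\delta|w|^mG^p)$. The second is at most, in absolute value,
$$C\delta|w|^{m-1}G^{p-1}|Xw|=C\delta\,(|w|^{m-2}E)^{1/2}(|w|^mG^p)^{1/2}.$$
For a small fixed $\delta$, the whole expression is therefore at least $C^{-1}H|w|^m$.

By (4.4),
$$\Big|\sum\Phi_k\sigma_k\Big|\le C|w|^{m-1}|\tau|+C|w|^mG^{p-1}\le C(H|w|^m)^{1/p'}|w|^{(m-c)/p}.$$
Consequently
$$\int H|w|^m\zeta^p\le C\int|w|^m|Y\zeta^p|+C\int(H|w|^m\zeta^p)^{1/p'}|w|^{(m-c)/p}|X\zeta|+C\varepsilon,$$
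and Young's inequality gives the claim. ∎

**Proposition 4.5.** Let $\gamma\in(0,1)$ satisfy $\gamma\,(ib+j(b+c))<1$. For every $m\ge0$ and $R<1/2$,
$$\int_{Q_R}|\Delta_hu|^m\le C\big(|h|^{\gamma(m-3)}+\varepsilon\big),\qquad0<|h|\le1/4.\tag{4.5}$$

*Proof.* The claim is trivial for $m\le3$. Put
$$s=\frac{1-\gamma(ib+j(b+c))}{i+2j}\in(0,1).$$
It suffices to prove (4.5) for $m>3$, assuming it for all exponents in $[0,m-s]$ and all radii.

Fix $R<R_0<R_1<R_2<1/2$ with $h_0:=R_0-R\le1/8$, and let $I(k)=\int_{Q_{R_2}}|w|^k$. For $m-1\le k\le m$, the induction hypothesis gives
$$I(k)\le I(k-s)\le C\big(|h|^{\gamma(k-3)-s}+\varepsilon\big).\tag{4.6}$$

Let $\chi(w)=|w|^{m-1}w$ and $g=\zeta\chi(w)$, with $\zeta$ a cutoff between $Q_{R_0}$ and $Q_{R_1}$. By Lemma 4.1, $Yg=\operatorname{div}_XF+S$ with
$$F=\zeta\chi'\,(\tau+\Delta_he),$$
$$S=\chi\,Y\zeta-(\chi'X\zeta+\zeta\chi''Xw)\cdot(\tau+\Delta_he)+\zeta\chi'\Delta_hf.$$
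From (4.4) and $|\tau||Xw|\le\Lambda E$ we get
$$|w|^{m-1}|Xw|\le|w|^{m-b}+H|w|^{m-b+c},$$
$$|w|^{m-1}|\tau|+|w|^{m-2}|\tau||Xw|\le C\big(H|w|^m+|w|^{m-c}\big).$$
Lemma 4.4, with the exponents $m-b+c$ and $m$, yields
$$\|g\|_1\le I(m),\qquad\|Xg\|_1\le C(I(m-b)+\varepsilon),\qquad\|F\|_1+\|S\|_1\le C(I(m-c)+\varepsilon).$$

Apply (4.2) with $\rho=|h|^{\gamma b}$ and $T=|h|^{\gamma(b+c)}$. Then $T\le T/\rho=|h|^{\gamma c}$, and the prefactor equals $|h|^s$. By (4.6),
$$\|\Delta_hg\|_1\le C\big(|h|^{\gamma(m-3)}+\varepsilon\big).$$
Since $|y-\tilde y|^m\le C|\chi(y)-\chi(\tilde y)|$, the same bound holds for $\int_{Q_R}|\Delta_h^2u|^m$ when $|h|\le h_0$.

Finally, $2\Delta_hu=\Delta_{2h}u-\Delta_h^2u$, so for $|h|\le h_0$,
$$\|\Delta_hu\|_{L^m(Q_R)}\le\tfrac12\|\Delta_{2h}u\|_{L^m(Q_R)}+C\big(|h|^{\gamma(m-3)/m}+\varepsilon^{1/m}\big).$$
Iterate until the increment exceeds $h_0$, where we use $|\Delta_hu|\le1$. The geometric series converge because $\gamma<1$, and (4.5) follows. ∎

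Since $b<1$, $b+c<2$ and $i+2j\ge2$, we can choose an admissible $\gamma$ with
$$\gamma\,(i+2j)>1.\tag{4.7}$$
This strict inequality is what allows us to remove the variable $x_n$.

## 5. The reduced equation: Freezing the degenerate variables

Let $0<\ell\le1/8$. Choose $0\le\eta\in C_c^\infty(-\ell,\ell)$ with $\int\eta=1$ and $|\eta|+|\dot\eta|\le C\ell^{-2}$. We write
$$\bar g(z')=\int g(z',x_n)\eta(x_n)\,dx_n,\qquad\Sigma=Q'_{1/4}\times(-\ell,\ell).$$

**Lemma 5.1.** There are $L_0,\beta_0>0$ with the following property. Let $n\ge1$ and $\omega\le1$. Suppose that $U$ is an $\omega$-solution and that $\int_{Q_{1/2}}|\Delta_hU|\le\omega$ for $|h|\le1/4$. Then $X'\bar U\in L^p(Q'_{1/4})$ and
$$Y'\bar U=\operatorname{div}_{X'}\big(\mathcal A_0(X'\bar U)+e_*\big)+f_*\quad\text{in }Q'_{1/4},$$
where
$$\|e_*\|_{p'}+\|f_*\|_{p'}+\|U-\bar U\|_{L^1(\Sigma)}\le C\ell^{-L_0}\omega^{\beta_0}.$$

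*Proof.* Call a quantity *small* if it is at most $C\ell^{-C}\omega^{1/C}$.

Lemma 4.4 with $m=2$ gives $\int_{Q_{1/4}}E\le C\omega$, because $2-c\geq1$. By (4.3) and Hölder's inequality,
$$\int_{Q_{1/4}}\big(|\Delta_hXU|^p+|\Delta_h\mathcal A_0(XU)|^{p'}\big)\le C\omega^{\min\{p,p'\}/2}.$$
Let $\sigma=\mathcal A_0(XU)+e$. Averaging over $|h|\le2\ell$ shows that the following are small:

- $U-\bar U$ in $L^1(\Sigma)$, $L^p(\Sigma)$ and $L^{p'}(\Sigma)$;
- $XU-\overline{XU}$ in $L^p(\Sigma)$;
- $\sigma-\bar\sigma$ in $L^{p'}(\Sigma)$.

Put $g^\flat=\int g\dot\eta\,dx_n=\int(g-\bar g)\dot\eta\,dx_n$. Then $U^\flat$ is small in $L^p\cap L^{p'}$, and $\sigma^\flat$ is small in $L^{p'}$. Integrating by parts in (3.1) gives
$$X_l'\bar U=\overline{X_lU}+q_lU^\flat,$$
$$Y'\bar U=\operatorname{div}_{X'}\bar\sigma+f_*,\qquad f_*=\bar f+q_0U^\flat-\sum_lq_l\sigma_l^\flat.$$
Thus $f_*$ is small in $L^{p'}$, and $X'\bar U-XU$ is small in $L^p(\Sigma)$.

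For vector-valued functions $\xi,\tilde\xi$, Assumption 2.2 implies
$$\|\mathcal A_0(\xi)-\mathcal A_0(\tilde\xi)\|_{p'}\le C\|\xi-\tilde\xi\|_p^{\min\{1,p-1\}}\big(\|\xi\|_p+\|\tilde\xi\|_p\big)^{(p-2)_+}.$$
Hence $e_*=\bar\sigma-\mathcal A_0(X'\bar U)$ is small in $L^{p'}(\Sigma)$. It does not depend on $x_n$, so it is also small in $L^{p'}(Q'_{1/4})$. ∎

**Proposition 5.2.** There are $\beta,L,C>0$, depending only on $\mathbb G,p,\Lambda$, with the following property. Let $\theta,s\in(0,1]$, and let $u$ be an $\varepsilon$-solution for $\mathcal A_0$ with growth $\theta$ on $[s,1]$. Then there is a weak solution $\phi(t,v)$ of
$$\partial_t\phi=\operatorname{div}_v\mathcal A_{0,s}(t,v,\nabla_v\phi)\quad\text{in }(-\tfrac12,\tfrac12)^{1+d},\qquad\operatorname{osc}\phi\le1,\tag{5.1}$$
such that
$$\int_{Q_{1/2}}|u_s-\phi|\le C\big(s^\beta+s^{-L}\varepsilon^\beta\big).\tag{5.2}$$

*Proof.* We argue by induction on $n$. A constant $\phi$ makes the left side of (5.2) at most one. We may therefore assume that $s$ is small and that $\varepsilon\le s^M$.

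*The case $n=0$.* The function $U=u_s$ is an $\varepsilon_1$-solution, with $\varepsilon_1=s^{-M}\varepsilon\le1$. Let $\phi$ solve the equation in (5.1) with $\phi=U$ on the parabolic boundary. The difference $y=\phi-U$ is obtained from the theory of monotone operators on $W_0^{1,p}\cap L^2$ [19, Chapter 2]. The weak maximum principle gives $\inf U\le\phi\le\sup U$.

Testing with $y$ and using Poincaré's inequality, we find
$$\sup_t\|y(t)\|_2^2+\int\big(\mathcal A_{0,s}(\nabla_v\phi)-\mathcal A_{0,s}(\nabla_vU)\big)\cdot\nabla_vy\le C\varepsilon_1\|\nabla_vy\|_p.$$
The integral is nonnegative. By Lemma 4.3(i), it is also at least $C^{-1}\|\nabla_vy\|_p^p-C$. Hence $\|\nabla_vy\|_p\le C$, and then $\|y\|_1\le C\varepsilon_1^{1/2}$.

*The inductive step.* Let $\nu\in(0,1/2]$, to be chosen. Put $\varrho=s^\nu$ and $r=4s^{1-\nu}$. Then $s=r\varrho/4$ and $s\le r\le4s^{1/2}\le1/4$.

The dilation $S_r$ multiplies $x_n$ by $r^\lambda$, where $\lambda=i+\kappa j\in[2,M]$. Take $\gamma$ as in (4.7). The quantity $\gamma\lambda-\theta$ is affine in $\theta$. It is positive at $\theta=0$, and at $\theta=1$ by (4.7). So $\gamma\lambda-\theta\ge2\beta_1$ for some $\beta_1\in(0,1]$ independent of $\theta$.

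Let $U=u_r$ and $m=4M/\beta_1$. For $|h|\le1/4$, Hölder's inequality and Proposition 4.5 give
$$\int_{Q_{1/2}}|\Delta_hU|\le r^{-\theta-M/m}\|\Delta_{r^\lambda h}u\|_{L^m(Q_{1/4})}\le C\big(r^{\beta_1}+r^{-M-1}\varepsilon^{1/m}\big)=:\omega.$$
Also, $U$ is an $\omega$-solution.

Suppose $\omega\le1$. Apply Lemma 5.1 with $\ell=(\varrho/4)^\lambda$, and set $V=(\bar U)_{1/4}$. For $R\in[\varrho/4,1/4]$ we have $\mathcal Q_R'\times(-\ell,\ell)\subset\mathcal Q_R$, and therefore
$$\operatorname{osc}_{\mathcal Q'_R}\bar U\le\operatorname{osc}_{\mathcal Q_R}U\le R^\theta.$$
Thus $V$ is a $C\ell^{-L_0}\omega^{\beta_0}$-solution on $\mathbb G'$ with growth $\theta$ on $[\varrho,1]$.

The induction hypothesis approximates $V_\varrho$ by a solution $\phi$ of (5.1). Moreover,
$$\int_{Q_1}|u_s-V_\varrho|\le C\varrho^{-M-1}\|U-\bar U\|_{L^1(\Sigma)}.$$
Since $\ell\ge(\varrho/4)^M$, these bounds combine to
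$$\int_{Q_{1/2}}|u_s-\phi|\le C\big(\varrho^{\beta_2}+\varrho^{-L_1}\omega^{\beta_2}\big),$$
with $\beta_2,L_1>0$ independent of $\nu$ and $\theta$. If $\omega>1$, the same inequality holds with a constant $\phi$.

Choose $\nu$ so that $\nu L_1\le\beta_1\beta_2/4$. Substituting the definitions of $\varrho$ and $\omega$ gives (5.2). ∎

## 6. Regularity

We recall the parabolic estimates that we need.

**Theorem 6.1.** Let $\phi$ be a weak solution as in (5.1). On $(-1/4,1/4)^{1+d}$ the following hold, with constants depending only on $d,p,\Lambda$.

(i) For some $\theta_0\in(0,1]$,
$$|\phi(t,v)-\phi(\tilde t,\tilde v)|\le C\big(|v-\tilde v|+|t-\tilde t|^{1/2}\big)^{\theta_0}.$$

(ii) If the field is $a_0|\xi|^{p-2}\xi$ with $a_0$ constant, then (i) holds with $\theta_0=1$, and $\|\nabla_v\phi\|_{C^{\alpha_0}}\le C$ for some $\alpha_0\in(0,1]$.

Part (i) is in [7, Chapters III and IV], and in [18] for $p=2$. Part (ii) goes back to [8] and [7, Chapters VIII and IX]. A statement covering every $p>1$, including the time regularity, is [16, Theorem 1.1]. It applies because continuous weak solutions are viscosity solutions [17].

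The gradient estimate requires one more assumption.

**Assumption 6.2.** We have $\mathcal A(z,\xi)=a(z)|\xi|^{p-2}\xi$, where $a\in C^{0,\vartheta}(\Omega)$ for some $\vartheta\in(0,1]$.

**Theorem 6.3.** Let $1<p<\infty$, let Assumptions 2.1, 2.2 and 2.3 hold, and let $u$ be a bounded weak solution of (1.2) in $\Omega$.

(a) We have $u\in C^{0,\alpha_1}_{\rm loc}(\Omega)$ for some $\alpha_1=\alpha_1(\mathbb G,p,\Lambda)\in(0,1/2]$.

(b) If Assumption 6.2 also holds, then $Xu\in C^{0,\alpha}_{\rm loc}(\Omega)$ for some $\alpha=\alpha(\mathbb G,p,\Lambda,\vartheta)>0$.

For compact $K\subset\Omega$, the seminorm $[u]_{C^{0,\alpha_1}(K)}$ is bounded in terms of $\mathbb G$, $p$, $\Lambda$, $\omega_{\mathcal A}$, $K$, $\Omega$, $\operatorname{osc}u$ and $\|f\|_\infty$. In case (b), $\|Xu\|_{C^{0,\alpha}(K)}$ is bounded in terms of these quantities, $\vartheta$ and $[a]_{C^{0,\vartheta}}$.

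The idea is to alternate two facts. A growth bound over a range of scales makes $u$ close to a parabolic solution, and the regularity of that solution extends the growth bound to smaller scales. In case (b) this works for every $\theta<1$. Since the gain in (5.2) does not depend on $\theta$, it then carries us beyond exponent one.

*Proof.* In case (a), take $\theta=\theta_0/4$. In case (b), take any $\theta\in(0,1)$ and use only fields $\mathcal A_0=a_0|\xi|^{p-2}\xi$. In both cases Theorem 6.1 gives $\theta'>\theta$ such that
$$\operatorname{osc}_{\mathcal Q_\rho}\phi\le C\rho^{\theta'}\qquad\text{for }\rho\le1/4.\tag{6.1}$$
Indeed, in (a) we can take $\theta'=\theta_0/2$. In (b) we take $\theta'=\min\{1,\kappa/2\}$, noting that $\kappa/2-\theta=p(1-\theta)/2>0$.

*Step 1. Propagation of the growth bound.* Let $\varepsilon\le1$. Say that $u$ is *normalized with defect $\varepsilon$* if it solves (1.2) in $Q_1$ under Assumption 2.2, with $Xu\in L^p(Q_1)$ and
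$$\operatorname{osc}_{Q_1}u\le1,\qquad|\mathcal A-\mathcal A_0|\le\varepsilon|\xi|^{p-1},\qquad|f|\le\varepsilon.$$
Suppose that such a $u$ has growth $\theta$ on $[s,1]$, where $s\le1/2$. By Lemma 4.3(i), $u_{1/2}$ is a $C\varepsilon$-solution. Proposition 5.2, applied to $u_{1/2}$ at scale $2s$, shows that (5.2) holds for $u$.

Use (6.1) to fix $\rho\le1/8$ such that every solution $\phi$ under consideration satisfies
$$\operatorname{osc}_{\mathcal Q_{2\rho}}\phi\le4\eta,\qquad\eta:=(\rho/2)^\theta/8.$$
Let $\delta$ be given by Lemma 4.3(ii) for this $\eta$, with $V=\mathcal Q_\rho$ and $W=\mathcal Q_{2\rho}$. Choose $s_0\le1/2$, and then $\varepsilon_0>0$, so that the right side of (5.2) is at most $\eta\delta$ for $s=s_0$ and $\varepsilon=\varepsilon_0$.

Let $u$ be normalized with defect $\varepsilon_0$ and have growth $\theta$ on $[\rho s_0,1]$. By (5.2), the subset of $\mathcal Q_{2\rho}$ where $u_{s_0}>\sup_{\mathcal Q_{2\rho}}\phi+\eta$ has measure at most $\delta$. Hence
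$$u_{s_0}\le\sup_{\mathcal Q_{2\rho}}\phi+2\eta\quad\text{in }\mathcal Q_\rho.$$
The same argument applies to $-u$, so $\operatorname{osc}_{\mathcal Q_\rho}u_{s_0}\le(\rho/2)^\theta$.

It follows that $u$ has growth $\theta$ on $[\rho s_0/2,1]$. Thus $u_{1/2}$ satisfies the same hypotheses as $u$. By iteration,
$$\operatorname{osc}_{\mathcal Q_r}u\le r^\theta\qquad\text{for all }r\in(0,1].\tag{6.2}$$

*Step 2. Proof of (a).* Return to the given solution, and let $z_0\in K$. Define $\tilde u$ by (3.3), with $\mu=\rho s_0/(1+\operatorname{osc}u)$. Let $\mathcal A_0$ be the rescaled field evaluated at $x=0$ in case (a), and at $z=0$ in case (b).

For a sufficiently small $R$, independent of $z_0\in K$, the function $\tilde u$ is normalized with defect $\varepsilon_0$. It has growth $\theta$ on $[\rho s_0,1]$ because $\operatorname{osc}\tilde u\le\rho s_0$. So it satisfies (6.2). Since $Q_{r^M}\subset\mathcal Q_r$, this proves (a) with $\alpha_1=\theta/M$.

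*Step 3. Affine approximation of the sections.* Consider case (b). Fix $J\ge1$ with $J\vartheta\beta\ge L+\beta$. Define $\beta_3$, and then choose $\theta<1$, so that
$$2\beta_3=\frac{\beta\alpha_1}{\alpha_1+1+d+n},\qquad(J+1)(1-\theta)\le\frac{\alpha_0\beta_3}2.\tag{6.3}$$
This is possible because $\beta,L,\alpha_0,\alpha_1$ do not depend on this choice of $\theta$.

Let $\tilde u$ be as in Step 2. For small $s$, the function $\tilde u_{s^J}$ satisfies (6.2) and is normalized with defect $Cs^{J\vartheta}$. Put $U=\tilde u_{s^{J+1}}$. By (5.2),
$$\int_{Q_{1/2}}|U-\phi|\le Cs^\beta$$
for some $\phi$ as in Theorem 6.1(ii).

Part (a) and Theorem 6.1 bound the $C^{0,\alpha_1}(Q_{1/4})$ seminorms of $U$ and $\phi$, uniformly in $s$. Interpolation therefore gives
$$\sup_{Q_{1/4}}|U-\phi|\le Cs^{2\beta_3}.$$
Hence, on $\{|v|\le s^{\beta_3}\}$, the section $U(0,\cdot,0)$ is within $Cs^{\beta_3(1+\alpha_0)}$ of an affine function.

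Set $r=s^{J+1+\beta_3}$. By (6.3), on $\{|v|\le r\}$ the section $\tilde u(0,\cdot,0)$ differs from an affine function by at most
$$Cs^{(J+1)\theta+\beta_3(1+\alpha_0)}\le Cr^{1+\alpha_2},\qquad\alpha_2=\frac{\alpha_0\beta_3}{2(J+1+\beta_3)}.$$
Scaling back, we obtain for all small $y$, all $l$ and all $z\in K$,
$$|u(z\exp(yX_l))+u(z\exp(-yX_l))-2u(z)|\le C|y|^{1+\alpha_2}.\tag{6.4}$$

*Step 4. Joint continuity of the gradient.* For $y>0$, let
$$P_y(z)=\frac{u(z\exp(yX_l))-u(z)}y.$$
By (6.4) on a larger compact set, $|P_{2y}-P_y|\le Cy^{\alpha_2}$. So $P_{2^{-k}y}$ converges uniformly near $K$ as $k\to\infty$. The limit is the distributional derivative $X_lu$, and $|X_lu-P_y|\le Cy^{\alpha_2}$. In particular $X_lu$ is bounded on $K$.

Together with (a), this gives
$$|X_lu(z)-X_lu(\tilde z)|\le Cy^{\alpha_2}+Cy^{-1}|z-\tilde z|^{\alpha_1}.$$
For nearby points take $y=|z-\tilde z|^{\alpha_1/2}$. This proves (b) with $\alpha=\alpha_1\alpha_2/2$. ∎

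**Remark 6.4.** Hölder continuity of $Xu$ cannot be improved to Lipschitz continuity. The function $|v|^{p'}+d\,(p')^{p-1}t$ solves the model equation, and for $p>2$ its gradient is exactly $C^{0,1/(p-1)}$. Boundedness must be assumed when $p$ is close to one, even for $n=0$; see [7].

## 7. Applications

### 7.1. The kinetic $p$-Laplace equation

Take $Y=\partial_t+v\cdot\nabla_x$ and $X_l=\partial_{v_l}$. These fields are left-invariant for the Galilean group law. Their only nonzero brackets are, up to sign, $[X_l,Y]=\partial_{x_l}$, so Assumption 2.1 holds. Passing to exponential coordinates replaces $x$ by $x-tv/2$, which does not affect Assumption 2.3. Theorem 6.3 gives the following.

**Corollary 7.1.** Let $d\ge1$ and $1<p<\infty$. Let $f$ be bounded, and let $a$ be bounded between positive constants. Let $u$ be a bounded weak solution of
$$\partial_tu+v\cdot\nabla_xu=\operatorname{div}_v\big(a\,|\nabla_vu|^{p-2}\nabla_vu\big)+f.$$
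If $a$ is measurable, with a modulus of continuity in $x$ that is uniform in $(t,v)$, then $u$ is locally Hölder continuous. If $a$ is Hölder continuous, then $\nabla_vu$ is locally Hölder continuous in $(t,x,v)$.

The same statement holds for the Kolmogorov chains
$$Y=\partial_t+v\cdot\nabla_{x^1}+x^1\cdot\nabla_{x^2}+\dots+x^{N-1}\cdot\nabla_{x^N},$$
in which the derivatives with respect to $x^k$ are brackets of type $(1,k)$.

### 7.2. The parabolic $p$-Laplace equation on Carnot groups

Let $\mathbb H$ be a Carnot group of any step, with horizontal basis $X_1,\dots,X_d$. Take $\mathbb G=\mathbb R\times\mathbb H$ and $Y=\partial_t$. The dilations of $\mathbb H$ and of time give Assumption 2.1.

**Corollary 7.2.** For every $1<p<\infty$, each bounded weak solution of
$$\partial_tu=\sum_lX_l\big(|Xu|^{p-2}X_lu\big)$$
in an open subset of $\mathbb R\times\mathbb H$ has a horizontal gradient that is locally Hölder continuous in space and time.

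For bounded solutions in the Heisenberg group, this removes the restriction $2\le p\le4$ of [5] and improves its conclusion from boundedness of the gradient to Hölder continuity.

## References

[1] B. Avelin, L. Capogna, G. Citti, K. Nyström, *Harnack estimates for degenerate parabolic equations modeled on the subelliptic p-Laplacian*, Adv. Math. 257 (2014).

[2] L. Brasco, E. Lindgren, A. Schikorra, *Higher Hölder regularity for the fractional p-Laplacian in the superquadratic case*, Adv. Math. 338 (2018).

[3] L. Capogna, *Regularity for quasilinear equations and 1-quasiconformal maps in Carnot groups*, Math. Ann. 313 (1999).

[4] L. Capogna, G. Citti, N. Garofalo, *Regularity for a class of quasilinear degenerate parabolic equations in the Heisenberg group*, Math. Eng. 3 (2021).

[5] L. Capogna, G. Citti, X. Zhong, *Lipschitz regularity for solutions of the parabolic p-Laplacian in the Heisenberg group*, Ann. Fenn. Math. 48 (2023).

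[6] F. de Feo, S. Federico, A. Święch, *Optimal control of stochastic delay differential equations and applications to path-dependent financial and economic models*, SIAM J. Control Optim. 62 (2024).

[7] E. DiBenedetto, *Degenerate Parabolic Equations*, Springer, 1993.

[8] E. DiBenedetto, A. Friedman, *Hölder estimates for nonlinear degenerate parabolic systems*, J. Reine Angew. Math. 357 (1985).

[9] H. Dietert, J. Hirsch, *Regularity for rough hypoelliptic equations*, preprint, 2022.

[10] H. Dietert, L. Niebel, R. Zacher, *Nonlinear kinetic diffusion equations with p-growth*, arXiv:2605.18521.

[11] A. Domokos, *Differentiability of solutions for the non-degenerate p-Laplacian in the Heisenberg group*, J. Differential Equations 204 (2004).

[12] G. B. Folland, *Subelliptic estimates and function spaces on nilpotent Lie groups*, Ark. Mat. 13 (1975).

[13] P. Garain, K. Nyström, *On regularity and existence of weak solutions to nonlinear Kolmogorov–Fokker–Planck type equations with rough coefficients*, Math. Eng. 5 (2023).

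[14] F. Golse, C. Imbert, C. Mouhot, A. Vasseur, *Harnack inequality for kinetic Fokker–Planck equations with rough coefficients and application to the Landau equation*, Ann. Sc. Norm. Super. Pisa Cl. Sci. 19 (2019).

[15] Z. Hao, X. Zhang, *Harnack estimates for nondivergence kinetic equations*, arXiv:2609.15534.

[16] C. Imbert, T. Jin, L. Silvestre, *Hölder gradient estimates for a class of singular or degenerate parabolic equations*, Adv. Nonlinear Anal. 8 (2019).

[17] P. Juutinen, P. Lindqvist, J. J. Manfredi, *On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation*, SIAM J. Math. Anal. 33 (2001).

[18] O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.

[19] J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.

[20] P.-L. Lions, *Viscosity solutions of fully nonlinear second-order equations and optimal stochastic control in infinite dimensions. Part I*, Acta Math. 161 (1988).

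[21] A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre, Y. Zhu, *An Aleksandrov estimate for kinetic equations with rough coefficients*, arXiv:2610.13921.

[22] S. Mukherjee, X. Zhong, *$C^{1,\alpha}$-regularity for variational problems in the Heisenberg group*, Anal. PDE 14 (2021).

[23] L. Niebel, *On the kinetic p-Laplace equation with nonlocal diffusion*, arXiv:2605.21080.

[24] A. Pascucci, S. Polidoro, *The Moser's iterative method for a class of ultraparabolic equations*, Commun. Contemp. Math. 6 (2004).

[25] M. Rosestolato, A. Święch, *Partial regularity of viscosity solutions for a class of Kolmogorov equations arising from mathematical finance*, J. Differential Equations 262 (2017).

[26] W. Wang, L. Zhang, *The $C^\alpha$ regularity of weak solutions of ultraparabolic equations*, Discrete Contin. Dyn. Syst. 29 (2011).
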